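\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\osc}{osc}

\title[The singular limit of the regularized Saint--Venant equations]{Global dissipative solutions of the regularized Saint--Venant equations and their convergence to entropy solutions}
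\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The regularized Saint--Venant (rSV) system was designed to approximate shallow water flows with shocks without adding viscosity or dispersion. Its smooth solutions develop cusps in finite time, and both its global solvability and its singular limit have remained open. We treat both problems for data of small oscillation, with no assumption on total variation or total energy. We construct global dissipative weak solutions that stay close to the rest state for all time, uniformly in the regularization length $\ell$. As $\ell\to0$, they converge strongly, along subsequences, to entropy solutions of the classical Saint--Venant equations. No a priori bound on the solutions is assumed. The main step is an $L^\infty$ estimate of Glimm--Lax type. It is derived from the energy lost at the cusps, a comparison with the Hopf--Lax formula, and a lower bound for the depth proved across all length scales.
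\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the limit $\ell\to0$ in the regularized Saint--Venant (rSV) equations
\begin{equation}\label{rSV}
\begin{split}
&h_t+(hu)_x=0,\qquad (hu)_t+\big(hu^2+\tfrac12h^2+P\big)_x=0,\\
&P-\ell^2h^3(P_x/h)_x=\ell^2\big(2h^3u_x^2-\tfrac12h^2h_x^2\big),
\end{split}
\end{equation}
for $x\in\R$ and $t>0$. Here $h>0$ is the depth, $u$ is the velocity, gravity is normalized to one, and $\ell>0$ is the regularization length. For smooth solutions, the last equation is what results from eliminating $u_t$ in the original definition
\[
P=\ell^2\big[h^3(u_x^2-u_{tx}-uu_{xx})-h^2(hh_{xx}+\tfrac12h_x^2)\big].
\]
Setting $P=0$ gives the classical Saint--Venant (cSV) equations.

Clamond and Dutykh \cite{CD} proposed \eqref{rSV} as a Hamiltonian approximation of cSV flows with shocks. Although smooth solutions conserve energy, Pu, Pego, Dutykh and Clamond \cite{PPDC} found that each cSV shock has a continuous, weakly singular rSV profile that dissipates energy at the classical rate. Liu, Pego and Pu \cite{LPP} proved local well-posedness and gradient blow-up, and asked whether small $H^1$ data have global weak solutions. Kim, Kwon and Shim \cite{KKS} then described a stable blow-up mechanism that produces a $C^{3/5}$ cusp. The well-posedness and blow-up results end at the first singularity. The purpose of the model, however, is to reproduce cSV flows after that time. Global existence and the limit $\ell\to0$ are both listed as open problems in \cite{Gu1}.

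More is known for related equations. The regularized Burgers equation has global dissipative solutions \cite{GJCP}. Guelmame \cite{Gu1} proved convergence to the entropy solution for convex scalar laws, and a rate was obtained in \cite{GH}. These proofs use an Oleinik inequality that is uniform in $\ell$, together with the resulting BV bound. For the Serre--Green--Naghdi equations with surface tension, global dissipative solutions of small energy were constructed in \cite{Gu2}. For the Camassa--Holm equation, convergence to the entropy solution can fail \cite{Gu3}.

Neither of the two positive approaches gives the limit for \eqref{rSV}. The energy keeps $h$ away from zero only when it is $O(\ell)$, which excludes every fixed nonconstant datum as $\ell\to0$. The scalar Oleinik argument fails because the squared gradient of each Riemann function is a source in the gradient equation for the other. In this paper we prove a bound that is uniform in $\ell$ and in time for all data of small oscillation, and we deduce convergence to entropy solutions.

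\subsection{Main results}
By scaling and Galilean invariance, we take the rest state to be $(h,u)=(1,0)$. Set
\[
\|f\|_\ell^2:=\sup_{x\in\R}\frac1\ell\int_x^{x+\ell}\big(|f|^2+\ell^2|f'|^2\big).
\]
This norm controls $\|f\|_{L^\infty}$ uniformly in $\ell$. A \emph{dissipative solution} is a continuous pair $(h,u)$ with $\inf h>0$ and $\sup_t\|(h-1,u)(t)\|_\ell<\infty$ that satisfies \eqref{rSV} in distributions with $P$ bounded, together with
\begin{equation}\label{ineq}
\mathsf e_t+\big(u(\mathsf e+\tfrac12h^2+P)+\ell^2h^3h_xu_x\big)_x\le0,\qquad
\mathsf e:=\tfrac12\big(hu^2+h^2+\ell^2h^3u_x^2+\ell^2h^2h_x^2\big).
\end{equation}
An \emph{entropy solution} of cSV is a bounded weak solution that satisfies \eqref{ineq} with $\ell=0$ and $P=0$. In both cases the weak formulations include the initial data.

\begin{theorem}\label{thm1}
For every $\delta>0$ there is $\eta>0$ with the following property. If $\ell>0$ and $\|(h_0-1,u_0)\|_\ell\le\eta$, then \eqref{rSV} has a global dissipative solution with data $(h_0,u_0)$ such that
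\[
\sup_{t\ge0}\|(h-1,u)(t)\|_\ell\le\delta .
\]
\end{theorem}

The number $\eta$ does not depend on $\ell$, and the energy may be infinite. Even for fixed $\ell$, the theorem answers the question raised in \cite{LPP}.

\begin{theorem}\label{thm2}
There is $\eta_0>0$ with the following property. Let $\|(h_0-1,u_0)\|_{L^\infty(\R)}\le\eta_0$. Let $(h^\ell,u^\ell)$ be the solutions constructed in Theorem~\ref{thm1} from the mollifications of $(h_0,u_0)$ at scale $\ell$. Then:
\begin{enumerate}
\item $P^\ell$ and $\ell^2(|h^\ell_x|^2+|u^\ell_x|^2)$ tend to zero in $L^1_{\rm loc}(\R\times[0,\infty))$ as $\ell\to0$;
\item every sequence $\ell\to0$ has a subsequence along which $(h^\ell,u^\ell)$ converges in $L^p_{\rm loc}(\R\times[0,\infty))$ for all $p<\infty$;
\item every such limit is a global entropy solution of cSV with data $(h_0,u_0)$, and its depth is bounded away from zero.
\end{enumerate}
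\end{theorem}

\subsection{Reformulation in mass coordinates}
Dividing space and time by $\ell$, we may assume that $\ell=1$. From now on $x$ denotes the Lagrangian mass coordinate. Put
\[
v=1/h,\quad U=(v,u),\quad U_*=(1,0),\quad p(v)=\tfrac12v^{-2},\quad c=h^{3/2}.
\]
The Riemann functions and their weighted gradients are
\[
w=u+2\sqrt h,\quad z=u-2\sqrt h,\quad \rho=h^2w_x,\quad\sigma=h^2z_x,\quad m=\rho^2+\sigma^2 .
\]
Then \eqref{rSV} becomes
\begin{equation}\label{lag}
v_t=u_x,\qquad u_t+(p(v)+P)_x=0,
\end{equation}
where $P-h^4P_{xx}=hq$ and $q:=\frac38\rho^2+\frac54\rho\sigma+\frac38\sigma^2$. The singular limit is now a question about large scales. Curves with $\dot x=c$ are called $2$-characteristics, and curves with $\dot x=-c$ are called $1$-characteristics.

\subsection{Overview of the proof}
We truncate the gradient equations and assume that the amplitude and the local gradient energy are small. The improvement of this assumption has four parts.

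First, the energy lost at steep gradients controls the cube of the local $L^2$ norm of $U_x$ (Proposition~\ref{cubic}). This takes the place of the usual viscous estimate.

Second, along a backward characteristic, the Riccati equation bounds the gradient energy of its own family by that of the other family. This lets us compare a potential for $z$ with the Hopf--Lax formula (Proposition~\ref{HL}). Iterating the comparison shows that small-scale oscillations decay, both in space-time averages and along individual characteristics (Proposition~\ref{decay}). The decay is summable over dyadic scales. It also gives the compactness in Theorem~\ref{thm2}.

Third, at large scales $w$ is almost nonincreasing and $z$ is almost nondecreasing along their characteristics. This bounds $h$ from above. For the lower bound we minimize an averaged depth over positions, times and scales, with a penalty that favors large scales. In the backward cone of a minimizer, the one-sided bounds on $w$ and $z$ become two-sided. An oscillation of size $A$ in the cone lowers $w$ by only $O(A^{8/7})$ per dyadic scale. This superlinear gain forces the minimum to occur at a scale that the initial energy controls.

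Finally, we transfer the bounds from large scales down to the unit scale.

\subsection{Discussion}
Theorem~\ref{thm1} is a counterpart for rSV of the $L^\infty$ bound of Glimm and Lax \cite{GL}, but the proof uses neither wave fronts nor a bound on total variation. Compensated compactness \cite{DiP} is not used for the singular limit.

Several ideas come from earlier work. The truncation and the Young measure argument of Appendix~\ref{app} follow Zhang and Zheng \cite{ZZ}; see also \cite{Gu1,Gu2}. Integrating the energy of one family along characteristics of the other is used in \cite{LPP,KKS}. Balance laws on regions bounded by characteristics are central to Dafermos' method \cite{Da}, and the entropy commutator in Proposition~\ref{MP} is Tartar's. The passage to a Hamilton--Jacobi equation is in the spirit of \cite{DOW}, and \eqref{BC} is a homogeneity estimate of B\'enilan--Crandall type \cite{BC}.

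We do not prove uniqueness of dissipative solutions, and Theorem~\ref{thm2} concerns the solutions constructed here. The whole family converges whenever the entropy solution is unique, for example while a Lipschitz solution exists \cite{Da}. In general we obtain convergence only along subsequences. Data of large oscillation are not covered.

\smallskip
\emph{Plan of the paper.} Section~\ref{s2} states the bootstrap proposition and derives both theorems from it. Sections~\ref{s3} and~\ref{s4} contain the estimates at the unit scale and at large scales. Section~\ref{s5} closes the bootstrap. Appendix~\ref{app} removes the truncation.

\section{Uniform estimates and proof of the main theorems}\label{s2}
Constants $C$, $c_0$ and those implicit in $\lesssim$ are positive and absolute unless stated otherwise. Integrals along curves are taken with respect to $t$, and $\avg$ denotes a mean value. For a density $\mu$ we write $\mu(S)=\iint_S\mu$. We put $r_\pm=\max(\pm r,0)$. The reflection $(x,u)\mapsto(-x,-u)$ exchanges $w$ with $-z$ and $\rho$ with $\sigma$. We use the reflected form of each statement freely.

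\subsection{The truncated system}
Fix a smooth $f_*$ with $0\le f_*(r)\le r_-^2$ and $f_*(r)=r^2$ for $r\le-1$. For $n\ge2$ we couple \eqref{lag} with
\begin{equation}\label{trunc}
P-h^4P_{xx}=hq+h^2F,\qquad F:=\nu f_*(\rho+\sigma+n),\qquad \nu:=\frac3{8h}.
\end{equation}
Let $D_\pm=\partial_t\pm c\partial_x$. Direct computation gives
\begin{gather}
D_+w=D_-z=-P_x,\qquad D_+h=-\sigma,\qquad D_-h=-\rho,\qquad c_x=2\nu(\rho-\sigma),\label{wz}\\
D_+\rho=-\nu\rho^2+f,\qquad f:=\nu\sigma^2+F-P/h^2,\label{ric}\\
(\rho^2)_t+(c\rho^2)_x=N_+:=2\nu\rho\sigma(\sigma-\rho)+2\rho(F-P/h^2).\label{rho2}
\end{gather}
We write $(\sigma^2)_t-(c\sigma^2)_x=N_-$ for the reflected identity. The cubic terms cancel in two combinations:
\begin{gather}
\tfrac14m_t+\tfrac14\big(c(\rho^2-\sigma^2)\big)_x=-Pu_x-\mu,\qquad \mu:=-\tfrac12(\rho+\sigma)F\ge\tfrac n2F,\label{micro}\\
\big((\rho^2-\sigma^2)/c\big)_t+m_x=2(\rho-\sigma)(F-P/h^2)/c.\label{pseudo}
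\end{gather}
For a constant state $\bar U$, write $U'=(v',u')=U-\bar U$. Then
\begin{equation}\label{energy}
E_t+J_x=-\mu,\qquad
\begin{aligned}E&:=\tfrac12u'^2+\tfrac12(h-\bar h)+p(\bar v)v'+\tfrac14m,\\ J&:=u'(p(v)-p(\bar v)+P)+\tfrac14c(\rho^2-\sigma^2).\end{aligned}
\end{equation}
We also use the operator
\begin{equation}\label{L}
\cL g:=(h^{-3/4}g)_t+(ch^{-3/4}g)_x=h^{-3/4}(D_+g+2\nu\rho g).
\end{equation}
For a Lipschitz function $\lambda\ge0$, equation \eqref{ric} gives
\begin{equation}\label{renorm}
h^{3/4}\cL\big(\sgn\rho\,(|\rho|-\lambda)_+^2\big)=2(|\rho|-\lambda)_+\big(f-\nu\lambda|\rho|-\sgn\rho\,D_+\lambda\big).
\end{equation}

We work with smooth periodic solutions of arbitrary period. The map $U\mapsto P_x$ is locally Lipschitz on $H^s$ for $s\ge2$ and satisfies tame estimates. The standard iteration for symmetrizable systems, as in \cite{LPP}, therefore gives a local smooth solution. It continues as long as $h$, $1/h$, $u$ and $U_x$ remain bounded.

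\subsection{Bootstrap argument}
We assume that
\begin{equation}\label{data}
\sup_x\int_x^{x+1}\big(|U-U_*|^2+m\big)(\cdot,0)\le\eta^2,
\end{equation}
and that, for $0\le t\le T$,
\begin{equation}\label{boot}
\|U(t)-U_*\|_{L^\infty}\le\delta,\qquad\sup_x\int_x^{x+1}m(\cdot,t)\le\delta^2 .
\end{equation}
The oscillation at scale $G$ is measured by
\[
V_G(x,t):=\frac1G\int_\R|U(x+r,t)-U(x,t)|^2e^{-|r|/G}\,dr .
\]
We write $\omega(s)$ for any function $Ce^{-c_0\sqrt{\log s}}$ of $s\ge1$. The constants in $\omega$ may depend on $\delta$ and may change from line to line.

\begin{proposition}\label{Boot}
For each sufficiently small $\delta>0$ there is $\eta>0$, independent of $n$, $T$ and the period, such that \eqref{data} and \eqref{boot} imply \eqref{boot} with $\delta/2$ in place of $\delta$. Moreover, for every square $Q\subset\R\times[1/\delta,T]$ of side $\tau$ and every $1\le G\le\tau$,
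\begin{equation}\label{compact}
\avg_Q(m+|P|)\lesssim\tau^{-2/3},\qquad \avg_QV_G\le\omega(\min\{G,\tau/G\}).
\end{equation}
\end{proposition}

The estimates \eqref{compact} are proved in Corollary~\ref{sets} and Proposition~\ref{decay}. The improvement of \eqref{boot} is proved in Section~\ref{s5}.

\subsection{Proof of Theorem~\ref{thm1}}
We split the proof into two steps.

Step 1: Cut off $U_0-U_*$ outside $[-n,n]$, mollify, and extend periodically. The resulting data converge in $H^1_{\rm loc}$ and satisfy \eqref{data} with $C\eta$ in place of $\eta$. Let $U_n$ be the corresponding solution of \eqref{lag} and \eqref{trunc}.

Suppose that \eqref{boot} holds on a bounded time interval. By \eqref{flux1} and \eqref{ricineq} below, $\rho$ and $\sigma$ have a finite upper bound $B$ there. Where $\rho\le-n-B-1$, the terms in $\rho^2$ cancel in \eqref{ric}, and $D_+\rho\ge-C(n+B)|\rho|-C$. Thus $U_x$ remains bounded. By Proposition~\ref{Boot} and continuity, $U_n$ is global and satisfies \eqref{boot} for all time.

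Step 2: By \eqref{boot} and \eqref{lag}, a subsequence of $U_n$ converges locally uniformly. Lemma~\ref{strong} shows that the gradients converge in $L^2_{\rm loc}$ and that $F_n\to0$ in $L^1_{\rm loc}$. We may therefore pass to the limit in \eqref{lag}, \eqref{trunc} and the inequality $E_t+J_x\le0$. The limit satisfies \eqref{boot} and \eqref{compact}. The change to Eulerian coordinates is bi-Lipschitz and turns these relations into \eqref{rSV} and \eqref{ineq}. Undoing the scaling and renaming $\delta$ proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm2}}
Fix a small $\delta$. The mollified data have $\|\cdot\|_\ell$ norm $O(\eta_0)$, so Theorem~\ref{thm1} applies. They converge to $(h_0,u_0)$ in $L^2_{\rm loc}$, and $\ell$ times their derivatives tends to zero in $L^2_{\rm loc}$.

A fixed square in $\{t>0\}$ has side comparable to $1/\ell$ after rescaling. The first estimate in \eqref{compact} gives (1) on such squares, and \eqref{boot} handles a neighborhood of $t=0$.

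Next take $G=\varsigma/\ell$ in the second estimate. In unscaled mass coordinates, it shows that $U^\ell$ differs from its spatial convolution with $(2\varsigma)^{-1}e^{-|x|/\varsigma}$ by a quantity that tends to zero in $L^2_{\rm loc}$ as $\ell\to0$ and then $\varsigma\to0$. For fixed $\varsigma$, these convolutions are uniformly Lipschitz in $(x,t)$ by \eqref{lag}. Hence $U^\ell$ is relatively compact in $L^2_{\rm loc}$. The changes of coordinates are uniformly bi-Lipschitz and the solutions are uniformly bounded, so (2) follows. Passing to the limit in \eqref{rSV} and \eqref{ineq} gives (3). \qed

\section{Estimates at the unit scale}\label{s3}
From now on $U$ is a smooth periodic solution satisfying \eqref{data} and \eqref{boot}, with $\delta$ small.

\subsection{Preliminary estimates}
Put $K(x)=e^{-|x|/2}$, $K_0(x)=\frac12e^{-|x|}$, $\mm=K*m$ and $\cG=(h^{-4}-\partial_x^2)^{-1}$. By the maximum principle, the kernel of $\cG$ lies between two kernels $(2\lambda)^{-1}e^{-\lambda|x-x'|}$ with $\lambda=1\pm C\delta$. Its $x$-derivative is bounded by a multiple of the kernel itself. Since $P=\cG(h^{-3}q+h^{-2}F)$ and $0\le F\lesssim m$, we obtain
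\begin{equation}\label{P}
\begin{gathered}
|P|+|P_x|\lesssim\cG m\lesssim\mm\lesssim\delta^2,\qquad P\ge c_0\cG\rho^2-C\cG\sigma^2,\\
P/h^2=K_0*q+O(\delta\mm+K*F).
\end{gathered}
\end{equation}
Testing \eqref{energy}, for $\bar U=U_*$, with a spatial cutoff and with an exponential weight gives
\begin{equation}\label{basic}
\mu(Q)\lesssim\delta^2G,\qquad \int_{|x-x_0|\le1+t}\big(|U-U_*|^2+m\big)(\cdot,t)\lesssim\eta^2(1+t),
\end{equation}
where $Q$ is any square of side $G\ge1$. The flux in \eqref{micro} relative to a $2$-characteristic $\gamma$ is $-c\sigma^2/2$. Testing \eqref{micro} with $(1-x+\gamma(t))_+$ on $x>\gamma(t)$ therefore gives, on any time interval $I$,
\begin{equation}\label{flux1}
\int_\gamma\sigma^2\lesssim\delta^2(1+|I|).
\end{equation}
Where $\rho\ge-n$ we have $F\le\nu\sigma^2$, and hence
\begin{equation}\label{ricineq}
D_+\rho\le-c_0(\rho^2+\cG\rho^2)+C(\sigma^2+K*\sigma^2).
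\end{equation}
We shall often use the following comparison:
\begin{equation}\label{ode}
\text{if $\dot y\le-\lambda y^2+g$ wherever $y>0$, with $g\ge0$, then }\ y(t)\le\frac1{\lambda\tau}+\int_{t-\tau}^tg .
\end{equation}

Call a point \emph{regular} if $\rho\ge-\delta$ there. Every horizontal unit segment contains a regular point. A \emph{regular} $2$-characteristic is an arc, contained in $t\ge1/\delta$, of the backward $2$-characteristic from a regular point. Regular $1$-characteristics are defined by reflection.

\begin{lemma}\label{regular}
We have $\rho,\sigma\le C(\delta+1/t)$. On a regular $2$-characteristic $\gamma$, we have $|\rho|\lesssim\delta$ and
\begin{equation}\label{own}
\int_\gamma(m+\cG m)\lesssim\delta+\int_\gamma(\sigma^2+K*\sigma^2).
\end{equation}
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{flux1}--\eqref{ode} with $\tau=\min(t,1/\delta)$. Suppose that $\rho$ crosses $[-2B\delta,-B\delta]$ upward along a characteristic in time $\tau$. Then $B\delta\le-c_0B^2\delta^2\tau+C\delta^2(1+\tau)$, which is impossible for a large absolute $B$. This gives the lower bound on $\gamma$. Integrating \eqref{ricineq} gives \eqref{own}.
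\end{proof}

In particular $(1+|\rho|+|\sigma|)F\lesssim\mu$ for $t\ge1/\delta$. In the rest of Sections~\ref{s3} and~\ref{s4} we assume $T\ge2/\delta$, and all sets and neighborhoods are taken in the slab $\R\times[1/\delta,T]$.

\subsection{A cubic estimate}
Call $\chi\ge0$ \emph{tempered} if $\chi(x,t)\lesssim e^{|x-x'|/10}\chi(x',t)$. Put
\[
D:=\mm^{3/2}+|\rho|\sigma^2+|\sigma|\rho^2+\mu .
\]

\begin{proposition}\label{cubic}
Let $\chi,\chi_1$ be integrable and tempered on $\R\times[t_1,t_2]$, with $\chi$ Lipschitz and $|\nabla\chi|\le\chi_1$. Then
\[
\iint\chi D\lesssim B:=\iint(\chi\mu+\chi_1\mm)+\sum_{i=1,2}\int(\chi\mm)(\cdot,t_i).
\]
\end{proposition}

\begin{proof}
Write $\la g\ra=\iint\chi g$ and $\cD=\la\mm^{3/2}\ra$. For $g\ge0$ we have $\la K*g\ra\lesssim\la g\ra$, and both $\chi$ and $K*g$ vary by a bounded factor on unit intervals. Hence
\[
\la\sqrt m\,\mm+m\sqrt\mm\ra\lesssim\cD,\qquad\la\sqrt m\,K*g\ra\lesssim\delta\la g\ra .
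\]
Also, $|\la\cL g\ra|\lesssim B$ whenever $|g|\lesssim m+\mm$.

Step 1: Taking $\lambda=0$ in \eqref{renorm} gives
\begin{equation}\label{c1}
|\la h^{-3/4}|\rho|f\ra|\lesssim B .
\end{equation}
By the definition of $f$ and by reflection, it follows that
\begin{equation}\label{c2}
\la|\rho|\sigma^2+|\sigma|\rho^2+|N_+|+|N_-|\ra\lesssim B+\cD .
\end{equation}

Step 2: We remove $\sigma$ from $f$ by a normal form. Let
\[
Z_1=K_0'*\sigma^2,\qquad Z_2=K_0*((h-1)\rho),\qquad Z=-\tfrac3{16}Z_1+\tfrac54Z_2 .
\]
Then $|Z|\lesssim\delta\sqrt\mm$. Since $K_0''*g=K_0*g-g$,
\[
D_+Z_1=-2(\sigma^2-K_0*\sigma^2)+O(\delta\sigma^2+\delta\mm+K*|N_-|).
\]
For $g=(h-1)\rho$, equations \eqref{wz} and \eqref{ric} give $g_t+(cg)_x=-\rho\sigma+O(\delta(m+\mm))$. The commutator $cK_0'*g-K_0'*(cg)$ is $O(\delta\mm)$, because $|c(x)-c(x')|\lesssim e^{|x-x'|/4}\sqrt{\mm(x)}$. Thus $D_+Z_2=-K_0*(\rho\sigma)+O(\delta\mm)$. By \eqref{P},
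\[
f=-\tfrac38K_0*\rho^2+D_+Z+O\big(\delta\sigma^2+\delta\mm+F+K*(F+|N_-|)\big).
\]
Moreover, $h^{3/4}\cL(|\rho|Z)=|\rho|D_+Z+Z\sgn\rho\,(\nu\rho^2+f)$. Inserting these identities in \eqref{c1} and using \eqref{c2}, we obtain
\begin{equation}\label{c3}
\la|\rho|K_0*\rho^2\ra\lesssim B+\delta\cD .
\end{equation}

Step 3: We control the concentrated part of $\rho^2$. Let $\alpha=(K*\rho^2)^{1/2}$. If $\alpha$ vanishes, add a constant under the root and let it tend to zero at the end. By \eqref{rho2}, $|D_+\alpha^2|\lesssim K*|N_+|+N_0$, where
\[
N_0(x)=\iint K\big(\max\{|x-x'|,|x-x''|\}\big)\sqrt{m(x')}\,m(x'')\,dx'dx''.
\]
The function $N_0$ varies by a bounded factor on unit intervals, and $\la N_0\ra\lesssim\cD$ by Young's inequality. Take $\lambda=L\alpha$ in \eqref{renorm}, with $L\ge1$ constant. We have
\[
(|\rho|-\lambda)_+|D_+\lambda|\le\rho^2\alpha^{-2}|D_+\alpha^2|,
\]
and $\rho^2\alpha^{-2}$ has bounded integral on unit intervals. Hence \eqref{c2} yields
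\begin{equation}\label{c4}
L\la\alpha\rho^2\mathbf 1_{|\rho|>2L\alpha}\ra\lesssim B+\cD .
\end{equation}

Step 4: On a unit interval $I$, put $m_I=\int_I\rho^2\mathbf 1_{|\rho|\le2L\alpha}$. Then $\int_I|\rho|K_0*\rho^2\gtrsim m_I^2/(L\alpha)$, so
\[
\alpha m_I\lesssim\alpha^3/L+L^2\int_I|\rho|K_0*\rho^2 .
\]
Since $\alpha(x)\le e^{|x-x'|/4}\alpha(x')$, we also have $\la\alpha^3\ra\lesssim\la\alpha\rho^2\ra$. Combining \eqref{c3}, \eqref{c4} and their reflections gives
\[
\cD\lesssim\cD/L+L^2(B+\delta\cD).
\]
Choose $L$ large and then $\delta$ small. Then $\cD\lesssim B$, and \eqref{c2} completes the proof.
\end{proof}

We call a Lipschitz curve $x=\Gamma(t)$ \emph{rightgoing} if $|\dot\Gamma-1|\le\frac12$, and \emph{leftgoing} if $|\dot\Gamma+1|\le\frac12$. The $G$-neighborhood of a set $S$ is denoted by $S_G$.

\begin{corollary}\label{sets}
Let $G\ge1$. For every bounded set $S$,
\begin{equation}\label{DS}
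D(S)\lesssim\mu(S_G)+G^{-3}|S_G|+\delta^2\big|S_G\cap\{t=1/\delta\text{ or }t=T\}\big|,
\end{equation}
where the last measure is length. In particular $\avg_Q(m+\mm)\lesssim G^{-2/3}$ on squares of side $G$. If $\Gamma$ is rightgoing and has duration at most $\tau$, where $\tau\ge G$, then
\begin{equation}\label{trace}
\int_\Gamma(\sigma^2+K*\sigma^2)\lesssim\mu(\Gamma_{3G})+\tau G^{-2}+\delta^2G .
\end{equation}
\end{corollary}

\begin{proof}
Let $g=\exp(-\operatorname{dist}(\cdot,S_G)/10)$. Apply Proposition~\ref{cubic} with $\chi=(1-\operatorname{dist}(\cdot,S)/G)_+^3+G^{-3}g$. We can choose $\chi_1$ with $\chi_1^3\lesssim G^{-3}g\chi^2$. Young's inequality and \eqref{basic} then give \eqref{DS}. The estimate on squares follows from \eqref{basic} and H\"older's inequality.

For $|r|\le G$, test the equation for $\sigma^2$ with $(1-(x-\Gamma-r)/G)_+$ on $x>\Gamma+r$. This gives
\[
\int_{\Gamma+r}\sigma^2\lesssim\delta^2G+\iint_{\Gamma_{2G}}\big(|N_-|+G^{-1}\sigma^2\big).
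\]
Now use $G^{-1}\mm\le\mm^{3/2}+G^{-3}$ and the proof of \eqref{DS}, together with \eqref{c2}. The range $|r|>G$ contributes $O(\tau e^{-G/2})$ to the convolution.
\end{proof}

Taking $G=1/\delta$ and using \eqref{basic}, we see that the left side of \eqref{trace} is always $O(\delta^2\tau+\delta)$.

\section{Estimates at large scales}\label{s4}
Let $\bar U=U_*+O(\delta)$ be a reference state, with sound speed $\bar c$ and Riemann functions $\bar w,\bar z$. Put
\[
a=u'-\bar cv',\quad b=u'+\bar cv',\quad N=p(v)-p(\bar v)+\bar c^2v'+P,\quad\kappa=\frac{p''(\bar v)}{8\bar c^2}.
\]
Then
\begin{equation}\label{ab}
\begin{gathered}
a_t+(\bar ca+N)_x=0,\qquad b_t+(-\bar cb+N)_x=0,\qquad N=\kappa(a-b)^2+P+O(|U'|^3),\\
(w-\bar w,\ z-\bar z,\ c-\bar c)=(a,\ b,\ 2\kappa(a-b))+O(|U'|^2).
\end{gathered}
\end{equation}

\subsection{Averages along a characteristic}
For $G>0$ let $\la g\ra_\pm(x,t)=G^{-1}\int_0^\infty g(x\pm r,t)e^{-r/G}dr$, and set
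\[
U_\pm^G=\la U\ra_\pm,\qquad\pi_G=|P|+\la P_-\ra_++\la P_-\ra_- .
\]
Along any $C^1$ curve $\Gamma$, equation \eqref{lag} gives
\begin{equation}\label{Udot}
\pm G\frac d{dt}U_\pm^G=\mathbf f-\la\mathbf f\ra_\pm,\qquad\mathbf f:=(-u,p+P)-\dot\Gamma U .
\end{equation}
Now let $\Gamma=\gamma$ be a $2$-characteristic, and take $\bar U=U^G_\pm(\gamma(t),t)$. Put $k_\pm=\bar w$, $l_\pm=\bar z$ and
\[
\cR=\la p(v)\ra_\pm-p(\bar v)+\la P_+\ra_\pm\gtrsim\la|v-\bar v|^2\ra_\pm .
\]
With $a$ and $b$ evaluated on $\gamma$, equations \eqref{ab} and \eqref{Udot} give
\begin{equation}\label{kl}
\begin{aligned}
\pm G\dot k_\pm&=-\kappa a^2+\kappa b^2-\cR+O\big(\delta(a^2+b^2)+\pi_G\big),\\
\pm G\dot l_\pm&=-2\bar cb+O(a^2+b^2+\cR+\pi_G).
\end{aligned}
\end{equation}

Let $V^z_G$ be defined like $V_G$, with $z$ in place of $U$. Since $l_\pm=\la z\ra_\pm+O(\cR)$, we have $b^2\lesssim V_G^z+\delta^2(a^2+\cR)$. The pair $(v,z)$ determines $U$. Integrating the first equation in \eqref{kl} for both signs therefore gives
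\begin{equation}\label{Vz}
\int_\gamma V_G\lesssim G+\int_\gamma(V_G^z+\pi_G).
\end{equation}

\begin{lemma}\label{straight}
Let $\gamma$ be a $2$-characteristic on $[t_0-\tau,t_0]$. Let $W(s)$ be the mean of $w$ along $\gamma$ over $[t_0-s/2,t_0-s/4]$. Let $0<\ve\le1$ and $G=\ve\tau$. Suppose that a function $\zeta(t)=-2+O(\delta)$ satisfies
\[
\int_\gamma\big((z-\zeta)^2+\pi_G\big)+G\,\osc\zeta\,\TV\zeta\lesssim\ve^2\tau .
\]
Then $|W(\tau)-W(\tau/2)|\lesssim\ve$ and $W(\tau)\le k_-(t_0)+C\ve$.
\end{lemma}

\begin{proof}
Mollify $\zeta$ at scale $G$. Then $S=(z-\zeta)^2+G^2\dot\zeta^2+\pi_G$ has integral $O(\ve G)$ along $\gamma$. For $\xi_\pm=l_\pm-\zeta$, the second equation in \eqref{kl} gives
\[
\pm G\tfrac d{dt}\xi_\pm^2\ge3\xi_\pm^2-CS-C\delta(a^2+\cR).
\]
Thus, for a large absolute $C'$, the functions $\tilde k_\pm=k_\pm-C'\xi_\pm^2$ satisfy
\begin{equation}\label{ktilde}
\pm G\tfrac d{dt}\tilde k_\pm\le-c_0(w-\tilde k_\pm)^2+CS .
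\end{equation}
Their difference $\Delta=\tilde k_+-\tilde k_-$ obeys $G\dot\Delta\le-c_0\Delta^2+CS$. Using \eqref{ode} in both time directions, we get $|\Delta|\lesssim\ve$ on $I=[t_0-\tau/2,t_0-\tau/8]$.

Up to errors $O(\ve)$, the function $\tilde k_+$ is nonincreasing and $\tilde k_-$ is nondecreasing. Hence both have oscillation $O(\ve)$ on $I$. By \eqref{ktilde}, $\avg_I(w-\tilde k_-)^2\lesssim\ve^2$. Both claims follow, since $\tilde k_-\le k_-(t_0)+C\ve$ on $I$.
\end{proof}

\subsection{Comparison with the Hopf--Lax formula}
We next estimate the $1$-waves that cross a $C^1$ curve $\Gamma$ with $\dot\Gamma=1+O(\delta)$. Fix a constant state $\bar U$ and a number $0<A\lesssim\delta$, and put
\[
\nn_0=(|U'|-A)_++(|\dot\Gamma-\bar c|-A)_+,\qquad\nn=m+|P|+\nn_0,\qquad\cE=A|U'|^2+\delta\nn .
\]
By \eqref{ab}, there are potentials with
\[
d\Phi=a\,dx-(\bar ca+N)\,dt,\qquad d\Psi=b\,dx+(\bar cb-N)\,dt .
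\]
We use the bi-Lipschitz coordinates
\[
r=x-\Gamma(t),\qquad y=x+\bar ct-\kappa\Phi/\bar c+\text{const}.
\]
Let $C_1$ be a large absolute constant. Choose parameters $R,\tau,\ve,\theta,r_0$ such that, with $d:=C_1AR$,
\[
10\le d\le\min\{\tau/10,\ve R\},\quad\tau\le R,\quad\ve\le\tfrac1{10},\quad C_1\delta\le\theta\le1,\quad\theta\ve R\le\tau,\quad|r_0|\le d .
\]
Suppose that $\Pi=\{r_0\le r\le2R,\ |y|\le4\tau\}$ lies in the slab. For integers $i$ with $|id|\le2\tau+d$, let $\Pi_i=\Pi\cap\{|y-id|\le3d\}$, and set
\[
\cN_i=\delta+\Big(\iint_{\Pi_i}\nn_0\Big)^{1/2}+\sup_{\Gamma'}\int_{\Gamma'}(\rho^2+K*\rho^2)+\sup_{\gamma'}\int_{\gamma'}\nn_0 .
\]
Here $\Gamma'$ ranges over leftgoing curves in $\Pi_i$, and $\gamma'$ over regular $1$-characteristics in $\Pi_i$. By \eqref{trace} and \eqref{basic}, for $1\le G\le\tau/20$,
\begin{equation}\label{sumN}
\sum_i\sup_{\Gamma'}\int_{\Gamma'}(\rho^2+K*\rho^2)\lesssim\Big(1+\frac Gd\Big)\mu(\Pi)+\frac\tau d\big(RG^{-2}+\delta^2G\big).
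\end{equation}
Finally, write
\[
[g]=\frac1R\iint_\Pi g+\frac1{\ve R}\iint_{\Pi\cap\{r\le3\ve R\}}g .
\]

\begin{proposition}\label{HL}
Suppose that $\cN_i\le d/C_1$ for all $i$. There is a function $\beta(y)$, independent of $r_0$, with $|\beta|\lesssim A$ and $\TV\beta\lesssim\tau/R$, such that
\begin{equation}\label{HLest}
\begin{split}
&\int_{r=r_0,\,|y|\le\tau}\big((z-\bar z-\beta)^2+\sigma^2\big)\,dy+\theta\,\mu\big(\{r_0\le r\le\ve R,\ |y|\le\tau\}\big)\\
&\qquad\lesssim\Big(\ve+\frac A\ve+\frac{\theta\ve R}\tau\Big)[|U'|^2]+[\nn]+\int_{\Pi\cap\{r=r_0\}}\cE\,dy+\frac A\ve\Big(\mu(\Pi)+\sum_i\cN_i\Big).
\end{split}
\end{equation}
\end{proposition}

If $A$ is a sufficiently large multiple of $\delta$, then $\nn_0=0$ and $\cN_i\lesssim\delta^2R+\delta$. The hypothesis then holds automatically.

\begin{proof}
Step 1: A corrected potential. Call a leftgoing curve \emph{admissible} if $|\dot y|\lesssim A+\nn_0+|P|$ along it. On such a curve,
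\[
\dot x+\bar c=\dot y-2\kappa a+O(|U'||\dot y|+|U'|^2+|P|).
\]
Consequently
\begin{equation}\label{along}
\dot\Psi=b\dot y-\kappa(a^2+b^2)-P+O(\cE),\qquad J-\dot xE=\tfrac12\bar c\,(a^2+\rho^2)+O(\cE).
\end{equation}

Choose $R_1\in[R,2R]$ at which $\int_{|y|\le4\tau}(|U'|^2+\nn)\,dy$ is at most its mean over $[R,2R]$. Let $\Psi_0'$ be $b(R_1,\cdot)$, truncated to $[-3A,3A]$ and extended by zero for $|y|>4\tau$. Let $\mathcal J(r,y)$ be the energy flux $\int(J-\dot xE)\,dt$ through the curve $y=\text{const}$ from $R_1$ to $r$. Define
\[
H(r,y)=\Psi(r,y)-\Psi(R_1,y)+\Psi_0(y)+2\kappa\mathcal J(r,y)/\bar c .
\]
With $g=|U'|^2+\nn$, put
\[
e_i(r)=\mu(\Pi_i)+\cN_i+\frac1R\iint_{\Pi_i}g+\int_{|y-id|\le3d}\big(g(R_1,y)+g(r,y)\big)\,dy,\qquad e(r)=\sum_ie_i(r).
\]

By \eqref{energy} and Green's formula, the energy fluxes through two leftgoing curves that cross $\Pi_i$ from $R_1$ to $r$ differ by $O(e_i(r))$. The same argument bounds the variation of $\mathcal J(r,\cdot)$ in $\Pi_i$. Since $\Psi_y=b+O(g)$, we obtain
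\begin{equation}\label{Hy}
\int_{|y-id|\le3d}|H_y-b|(r,y)\,dy\lesssim e_i(r).
\end{equation}
Averaging over the curves $y=\text{const}$ shows that each of these fluxes is $O(e_i(r)/A)$. By \eqref{along}, an admissible crossing therefore satisfies
\begin{equation}\label{err}
\int\cE\lesssim e_i(r)+\int(Ab^2+\delta\nn).
\end{equation}
The terms in $a^2$ cancel in $H$. Thus, for an admissible curve in $\Pi_i$ from $(R_1,y_0)$ to $(r,y)$,
\begin{equation}\label{action}
H(r,y)-\Psi_0(y_0)=\int\big(b\dot y-\kappa b^2-P+O(Ab^2+\delta\nn)\big)\,dt+O(e_i(r)).
\end{equation}

Step 2: Two-sided comparison. Put $s=(R_1-r)/(2\bar c)$. On admissible curves $\dot s=1+O(A+\nn_0+|P|)$. Let
\[
\Psi^\flat(s,y)=\min_{y_0}\Big\{\Psi_0(y_0)+\frac{(y-y_0)^2}{4\kappa s}\Big\},
\]
which solves $\Psi^\flat_s+\kappa(\Psi_y^\flat)^2=0$. We claim that, for $r_0\le r\le3\ve R$ and $|y-id|\le d$,
\begin{equation}\label{sandwich}
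\Psi^\flat((1+CA)s,y)-Ce_i(r)\le H(r,y)\le\Psi^\flat((1-CA)s,y)+Ce_i(r).
\end{equation}

For the upper bound, use the straight segment in the $(s,y)$ plane from the minimizing $y_0$ to $(s,y)$. Its slope $\xi$ is $O(A)$, and
\[
b\xi-\kappa(1-CA)b^2\le\frac{\xi^2}{4\kappa(1-CA)}.
\]
Average \eqref{action} over translations of this segment in $y$ by at most $\max\{1,(\iint_{\Pi_i}\nn_0)^{1/2}\}$. The endpoint values change by $O(e_i(r))$, and the averaged integral of $\nn_0$ is $O(\cN_i)$. By \eqref{P}, $-P+C\delta|P|\le-c_0\cG\sigma^2+CK*\rho^2$. After averaging, the negative term absorbs $C\delta\sigma^2$, up to $O(\delta^2)$ from the ends. The terms in $\rho^2$ are $O(\cN_i)$. This proves the upper bound.

For the lower bound, move horizontally to the right by at most one, to the endpoint of a regular $1$-characteristic. This costs $O(\delta)$. Follow the characteristic backward to $r=R_1$. Along it,
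\begin{equation}\label{ydot}
\dot y=2\kappa b+O(|U'|^2+|P|),
\end{equation}
and $\int\nn\lesssim\cN_i$ by \eqref{own}, as long as it stays in $\Pi_i$. Hence $\int|\dot y|\lesssim AR+\cN_i$, and it does stay in $\Pi_i$ if $C_1$ is large. By \eqref{ydot} and \eqref{err}, the right side of \eqref{action} is at least
\[
\frac{1-CA}{4\kappa}\int\Big(\frac{dy}{ds}\Big)^2ds-Ce_i(r).
\]
The Cauchy--Schwarz inequality completes the proof of \eqref{sandwich}.

Step 3: The incoming energy. Let $s_*=(1+C'A)R_1/(2\bar c)$, with $C'$ so large that $s_*\ge(1+CA)s$ whenever $r\ge-d$. Put $\beta=\Psi^\flat_y(s_*,\cdot)$. Then $|\beta|\le3A$ and $\beta'\le C/R$. The variation of $\beta$ is therefore $O(A)$ on each strip and $O(\tau/R)$ in total.

The function $\Psi^\flat$ is concave in $1/s$, being a minimum of affine functions of $1/s$. Hence
\begin{equation}\label{BC}
(\Psi_y^\flat(s,y))^2\le(s_*/s)^2\beta(y)^2\qquad\text{for a.e. $(s,y)$ with }s\le s_* .
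\end{equation}
The $L^2$ norm of $\Psi^\flat_y$ is nonincreasing in $s$. Therefore \eqref{sandwich} implies
\begin{equation}\label{L1}
\int_{|y|\le2\tau}|H(r,y)-\Psi^\flat(s',y)|\,dy\lesssim d\,e(r)\qquad\text{if }|s'-s|\lesssim d .
\end{equation}

Let $\zeta(y)$ be a cutoff equal to one on $[-\tau,\tau]$ and supported in $[-2\tau,2\tau]$. Let $\chi(r)$ be a smooth probability density on $[\ve R,3\ve R]$ with $|\chi'|\lesssim(\ve R)^{-2}$. By \eqref{along}, $H_s=-\kappa b^2+O(A|U'|^2+\nn)$. Subtract the equation for $\Psi^\flat$ and test with $\chi\zeta$. Writing $\mathcal B$ for the right side of \eqref{HLest}, we obtain from \eqref{BC} and \eqref{L1} that
\begin{equation}\label{incoming}
\iint\chi\zeta(b^2+\sigma^2)\,dr\,dy\le\int\zeta\beta^2\,dy+C\mathcal B .
\end{equation}

Step 4: Transport to $r=r_0$. Let
\[
E_-=\tfrac12\Big(E+\bar cu'v'-\frac{\bar c}{4c}(\rho^2-\sigma^2)\Big).
\]
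By \eqref{lag}, \eqref{pseudo} and \eqref{energy}, the source terms containing $P$ cancel, and
\[
(E_-)_t+(J_-)_x=\tfrac14F\big((1+\bar c/c)\sigma+(1-\bar c/c)\rho\big)\le C\delta\mu .
\]
Here $E_-=\frac14(b^2+\sigma^2)+O(\cE)$ and $J_-=-\frac14\bar c(b^2+\sigma^2)+O(\cE)$. Thus $E_-+\theta E$ has production at most $-\theta\mu/2$. Its flux toward smaller $r$ is $(\frac{1+\theta}4(b^2+\sigma^2)+O(\cE))\,dy$, and its flux density across $y=\text{const}$ is $O(\theta g)$. Test with $\zeta(y)\int_r^\infty\chi$ on $r\ge r_0$, and use \eqref{incoming}. This gives
\begin{equation}\label{outgoing}
\int_{r=r_0}\zeta(b^2-\beta^2+\sigma^2)\,dy+c_0\theta\,\mu\big(\{r_0\le r\le\ve R,\ |y|\le\tau\}\big)\le C\mathcal B .
\end{equation}

Finally, let $H_0=H(r_0,\cdot)-\Psi^\flat(s_*,\cdot)$. By \eqref{sandwich}, $H_0\ge-Ce_i(r_0)$ for $|y-id|\le d$. Also $(\zeta\beta)'\le C/R$ as a measure. Using \eqref{Hy} and \eqref{L1}, we get
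\[
\int_{r=r_0}\zeta\beta(\beta-b)\,dy\le\int H_0\,d(\zeta\beta)+CAe(r_0)\lesssim Ae(r_0)\lesssim\mathcal B .
\]
Add twice this inequality to \eqref{outgoing}. Since $(z-\bar z-b)^2\lesssim\cE$, the result is \eqref{HLest}.
\end{proof}

\subsection{Decay of small-scale oscillations}

\begin{proposition}\label{decay}
Let $\gamma$ be a regular characteristic of duration $\tau$, let $Q$ be a square of side $\tau$, and let $1\le G\le\tau$. Then
\[
\avg_\gamma(V_G+m+\cG m)+\avg_QV_G\le\omega(\min\{G,\tau/G\}).
\]
\end{proposition}

\begin{proof}
Let $L$ be large in terms of $\delta$, and suppose that $L^2\le G\le R/L$ and $R\le\tau/L$. Let $\Gamma$ be either the $2$-characteristic $\gamma$ or the intersection of $Q$ with a line of slope one. Put
\[
X(G)=\frac1\tau\int_\Gamma V_G,\qquad Z(G)=\frac1\tau\int_\Gamma V_G^z,\qquad Y=\frac1\tau\int_\Gamma(m+\cG m).
\]
Discard pieces of duration $CR$ at the ends of $\Gamma$, and cover the rest by windows of duration comparable to $R$. On each window apply Proposition~\ref{HL} with both length parameters equal to $R$, and with $A=C\delta$, $\ve=\delta^{1/2}$, $\theta=1$. Take $\bar U$ to be the value of $U_+^R$ at the center of the window.

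We sum the resulting estimates over the windows and divide by $\tau$. By \eqref{Udot} and Corollary~\ref{sets}, the traces of $|U'|^2$ on $\Gamma$ contribute $O(X(R)+Y+1/L)$. The terms $[|U'|^2]$ therefore contribute $O(X(R)+X(\ve R)+Y+1/L)$. So do the terms $\mu(\Pi)$, by \eqref{energy} with a cutoff at scale $R$. By Corollary~\ref{sets}, and by \eqref{sumN} with $d^{1/2}$ in place of $G$, the terms $[\nn]$ and the remaining parts of $\sum\cN_i$ contribute at most $C_\delta/L$.

Use $r_0=0$, and also average over $|r_0|\le d$ with weight $G^{-1}e^{-|r_0|/G}$. At a given time, the values of $y$ on $\Gamma$ and on $\Gamma+r_0$ differ by $O(|r_0|)$. The corresponding values of $\beta$ thus differ by $O(|r_0|)$ in squared $L^2$ norm on each window. The weight of $|r_0|>d$ is at most $C_\delta/L$. We obtain
\begin{equation}\label{iter}
Z(G)+\frac{\mu(\Gamma_{3G})}\tau\le C\delta^{1/2}\big(X(R)+X(\ve R)+X(G)+Y\big)+\frac{C_\delta}L,
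\end{equation}
where the bound for $\mu$ uses $r_0\in[-14G,-7G]$.

If $\Gamma=\gamma$, then \eqref{own}, \eqref{trace} and \eqref{Vz} bound $X(G)+Y$ by a multiple of the left side of \eqref{iter}, plus $C/L$. Hence $X^*(R)=Y+\sup_{L^2\le G\le R}X(G)$ satisfies
\[
X^*(R/L)\le\tfrac12X^*(R)+C_\delta/L .
\]
Iterate from $R=\tau/L$, with $L=\exp\sqrt{\log\min\{G,\tau/G\}}$. The number of steps is comparable to $\log L$, and the estimate on $\gamma$ follows.

For $Q$, integrate \eqref{iter} over all lines of slope one. The mean of $Y$ is $O(\tau^{-2/3})$. Adding the reflected estimate for $w$ gives the same recursion for $\avg_QV_G$.
\end{proof}

This allows us to pass from area estimates to estimates on characteristics. Let $g\ge0$ be a $1$-Lipschitz function of $U$. Suppose that a set $S$ contains, at each time, a horizontal segment of length $G$ with one endpoint on the regular characteristic $\gamma$. Then
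\begin{equation}\label{transfer}
\int_\gamma g\le\frac1G\iint_Sg+\tau\,\omega(\min\{G,\tau/G\}).
\end{equation}

\subsection{An approximate maximum principle}
An entropy pair $(\varphi,\psi)$ is a solution of $\psi_w=c\varphi_w$, $\psi_z=-c\varphi_z$. It satisfies $\varphi_t+\psi_x=-\varphi_uP_x$ and $\varphi_{vv}=c^2\varphi_{uu}$. For $k$ near $2$, solving two Goursat problems gives smooth pairs $(\varphi,\psi)$ and $(\tilde\varphi,\tilde\psi)$, depending smoothly on $k$, such that
\begin{gather*}
\varphi=\psi=0,\quad\tilde\varphi=c^{-1/2},\quad\tilde\psi=c^{1/2}\qquad\text{on }w=k,\\
\varphi=w-k,\quad\tilde\varphi=\text{const}\qquad\text{on }z=-2 .
\end{gather*}
We have $(\psi-c\varphi)_w=-c_w\varphi$, the same identity for the second pair, and $c_w=\frac34+O(\delta)$. For $k=2+O(\delta)$ it follows that
\begin{equation}\label{comm}
\psi-c\varphi\le-c_0(w-k)^2,\qquad\varphi\tilde\psi-\psi\tilde\varphi\le-c_0(w-k)^2 .
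\end{equation}
At $U_*$, with $k=2$, the second derivative of $\varphi$ in both directions $(\pm1,1)$ equals $w_{vv}=\frac32$. Hence
\begin{equation}\label{hess}
\varphi_{uu}=\tfrac34+O(\delta),\qquad\varphi_{uv}=O(\delta).
\end{equation}

For $G\ge40$, define $k=k_G(x,t)$ by
\[
\mathcal I:=\int_x^\infty\varphi\chi\,dx'=0,\qquad\chi(x'):=\exp\Big(-\frac1G\int_x^{x'}\tilde\varphi\Big).
\]
This determines $k$, because $\partial_k\mathcal I=-G(1+O(\delta))$. Since $\varphi=(w-k)(1+O(\delta))$, the number $k_G$ is a mean of $w$ with a weight bounded by $CG^{-1}e^{-(x'-x)/(2G)}$. In particular,
\begin{equation}\label{kw}
|k_G(x',t)-w(x,t)|^2\lesssim V_{2G}(x,t)\qquad\text{if }|x-x'|\le1 .
\end{equation}

\begin{proposition}\label{MP}
Let $\gamma$ be a regular $2$-characteristic on an interval $I$ of length $\tau\ge G$, and put $k(t)=k_G(\gamma(t),t)$. For every $t_2\in I$,
\[
\frac1\tau\int_{I\cap\{t\le t_2\}}(k(t_2)-k(t))_+\,dt\le\frac\tau G\,\omega(G),\qquad\avg_\gamma(w-k)^2\le\frac{CG}\tau+\omega(G).
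\]
\end{proposition}

\begin{proof}
Put $r=x-\gamma(t)$, and extend $\chi$ by $e^{r/10}$ for $r<0$. Let
\[
V=(w(\gamma)-k)^2+\frac1G\int_{r>0}\chi(w-k)^2,\qquad S=\int\big(e^{-|r|/10}+G^{-1}e^{-|r|/(2G)}\big)\mm\,dx .
\]
H\"older's inequality gives $\int e^{-|r|/10}m\lesssim(\cG m(\gamma))^{1/40}$. Thus $\avg_IS\le\omega(G)$, by Proposition~\ref{decay} and Corollary~\ref{sets}.

Differentiate $\mathcal I$ along $\gamma$ with $k$ fixed. A term proportional to $\mathcal I$ vanishes, and what remains is
\[
(\psi-c\varphi)(\gamma)+\frac1G\int_{r>0}\chi(\varphi\tilde\psi-\psi\tilde\varphi)-\int_{r>0}\chi\varphi_uP_x+\frac1G\int_{r>0}\chi\varphi\int_\gamma^x\tilde\varphi_uP_x .
\]
This equals $G(1+O(\delta))\dot k$. Integrate the terms in $P_x$ by parts, and use \eqref{comm} and \eqref{hess}. We obtain
\begin{equation}\label{kdot}
G\dot k\le-c_0V+\frac34\int_{r>0}\chi Pu_x+C\delta\int\chi\mm^{3/2}+CS,\qquad G|\dot k|\lesssim V+S+\int\chi\mm^{3/2}.
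\end{equation}
A tempered majorant of $|\nabla\chi|$ is
\[
\chi_1=Ce^{-|r|/10}+\frac CG\mathbf 1_{r>0}\,\chi\Big(1+r|\dot k|+\int_\gamma^x\mm^{3/2}\Big).
\]
By Fubini's theorem and \eqref{kdot}, it satisfies $\int\chi_1\mm\lesssim S+\delta^2V+\delta^2\int\chi\mm^{3/2}$.

Test \eqref{micro} with $\chi$ on $r>0$, $t_1\le t\le t_2$. The boundary term on $\gamma$ has a favorable sign, so
\[
\iint_{r>0}\chi Pu_x\le-\iint_{r>0}\chi\mu-\frac14\Big[\int_{r>0}\chi m\Big]_{t_1}^{t_2}+C\iint\chi_1\mm .
\]
Testing \eqref{micro} with $e^{-|r|/10}$ gives $\iint_{r<0}\chi\mu\lesssim1+\int_IS$. Now integrate \eqref{kdot} and apply Proposition~\ref{cubic}. For small $\delta$, the error $C\delta\iint\chi\mm^{3/2}$ is absorbed by the negative terms in $\mu$, $V$ and $m(t_2)$. This yields
\[
G\big(k(t_2)-k(t_1)\big)+c_0\int_{t_1}^{t_2}V\le C\Big(1+GS(t_1)+\int_IS\Big).
\]
Averaging in $t_1$ gives the first claim. Taking $[t_1,t_2]=I$ gives the second.
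\end{proof}

\section{Closure of the bootstrap assumptions}\label{s5}
Assumption \eqref{boot} remains true when $\delta$ is increased. In Sections~\ref{s51} and~\ref{s52} we use it with a fixed small absolute value $\delta=\delta_0$. All constants obtained there are therefore independent of the $\delta$ in Proposition~\ref{Boot}.

\subsection{A lower bound for the depth}\label{s51}
Recall that $w-z=4\sqrt h$. Define
\[
\cF(x,t,M)=w\big(U_-^M(x,t)\big)-z\big(U_+^M(x+M,t)\big).
\]

\begin{lemma}\label{lower}
If $L$ is sufficiently large and $\eta\le L^{-2}$, then $\cF(x,t,L)\ge4-C(\log L)^{-200}$ for $L^2\le t\le T$.
\end{lemma}

\begin{proof}
Step 1: A minimization. Let $L_0$ be a large constant, depending on $\delta_0$, and put $\Xi(s)=(2\log L_0/\log s)^{200}$. Take $L$ so large that $\Xi(L)\le\frac1{10}$. Minimize
\[
\cF(x,t,M)+\Xi(M)-\Xi(t/M)\qquad\text{over }M\ge L_0,\quad LM\le t\le T .
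\]
A minimizer $(x_0,t_0,M)$ exists by periodicity. Since $\cF=4+O(\delta_0)$, comparison with $M=L$ shows that $M\ge L_0^2$. If $t_0/M\le L^2$, then \eqref{basic} gives $\cF(x_0,t_0,M)\ge4-C\eta L$, and the lemma follows. We assume that $t_0/M>L^2$ and derive a contradiction.

Put
\[
\Lambda=\min\{\log M,\log(t_0/M)\},\qquad\lambda=\Xi(e^\Lambda)/\Lambda,\qquad\lambda_1=\lambda\Lambda^{1/100}.
\]
Then $\Lambda\ge2\log L_0$, $\Lambda^{-201}\le\lambda\le\Lambda^{-1}$ and $\lambda_1\le\lambda^{0.99}$. A quantity is \emph{negligible} if it decays faster than every power of $\Lambda$. Constants depending on $\delta_0$ will multiply only negligible quantities.

Draw a regular $2$-characteristic $\gamma$ backward from within unit distance of $(x_0,t_0)$, and a regular $1$-characteristic $\gamma'$ backward from within unit distance of $(x_0+M,t_0)$, both starting at time $t_0$. Call $t_0-t$ the \emph{height}, and let $\cC(s)$ be the region between $\gamma$ and $\gamma'$ at heights at most $s$. All heights used below are at most $M\Lambda^{N_1}$, for an absolute $N_1$. We say that $g\le0$ \emph{essentially} on $\cC(s)$ if
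\[
\iint_{\cC(s)}g_+\le M^2\exp(-\Lambda^{1/300}).
\]
Define $\bar U$ by $\bar w=w(U_-^M(x_0,t_0))$ and $\bar z=z(U_+^M(x_0+M,t_0))$.

Let $G_0=M\exp(-\Lambda^{1/100})$. By Proposition~\ref{decay}, the integral of $V_{2G_0}^{1/2}$ over the cone is at most $M^2\exp(-c_0\Lambda^{1/200})$. By minimality, $\cF(x,t,G_0)\ge\bar w-\bar z-C\lambda_1$ in the cone. Since $|\cF(x,t,G_0)-(w-z)|^2\lesssim V_{2G_0}$, we conclude that
\begin{equation}\label{min}
w-z\ge\bar w-\bar z-C\lambda_1\qquad\text{essentially.}
\end{equation}

Step 2: The change of $w$ along $\gamma$. Let $W(s)$ be as in Lemma~\ref{straight}. Suppose that $s\ge M$, $\lambda_1\le A\lesssim\delta_0$, and $|U'|\le A$ essentially on $\cC(s/A)$. We claim that Lemma~\ref{straight} applies on the heights $[0,s]$ with any $\ve$ comparable to $A^{8/7}$. In particular,
\begin{equation}\label{drop}
|W(s)-W(s/2)|\lesssim A^{8/7}.
\end{equation}

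Use \eqref{transfer} with $G=M\exp(-\Lambda^{1/400})$, and Proposition~\ref{decay}. Along any regular characteristic in $\cC(s/A)$, they show that the integral of $(|U'|-A)_++m+|P|$ is a negligible multiple of $M$. For a short arc, we apply Proposition~\ref{decay} to a backward extension. The energy identity on the cone then gives $\mu(\cC(R))\lesssim A^2R$ for $As\le R\le s/(2A)$, up to an additional $A^2M$ when $R<M$. If we keep only the part within distance $CR$ of $\gamma$, a cutoff removes this additional term.

Cover the heights $[As,s]$ by $O(\log(1/A))$ windows, each of length $\tau$ equal to a small fixed fraction of its height. On each window apply Proposition~\ref{HL} with $\Gamma=\gamma$, $2A$ in place of $A$, and
\[
R=A^{-1/6}\tau,\qquad\ve=A^{1/2},\qquad\theta=1,\qquad r_0=0 .
\]
By \eqref{ydot}, $y$ changes by $O(AR)\ll\tau$ along $\gamma'$ up to height $CR$. Hence $\Pi$ lies in the cone, and $\mu(\Pi)\lesssim A^2R$. Use \eqref{sumN} with $G=M^{1/2}$. Apart from multiples of $\mu(\Pi)$, all terms involving $\nn$ or $\cN_i$ are negligible multiples of $M$. The right side of \eqref{HLest} is therefore $O(A^{7/3}\tau)$.

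Define $\zeta=\bar z+\beta$ on the windows, and $\zeta=\bar z$ at heights below $As$. Then
\[
\int_\gamma(z-\zeta)^2\lesssim A^{7/3}s,\qquad\osc\zeta\,\TV\zeta\lesssim A^{7/6}\log(1/A).
\]
The mean of $\pi_G$ is negligible, so the claim follows.

Step 3: Bounds inside the cone. Let $s\ge M$, and let $s'$ be a dyadic multiple of $M$ comparable to $sA^{-2}$. Suppose that $|U'|\le A$ essentially on $\cC(s')$. Let $\tilde\gamma$ be the backward $2$-characteristic from a regular point $(x,t)\in\cC(s)$. It stays to the right of $\gamma$.

The function $x-\bar ct+\kappa\Psi/\bar c$ is increasing in $x$. Its derivative along $2$-characteristics is $2\kappa(w-\bar w)+O(|U'|^2+|P|)$. Its values on $\tilde\gamma$ and $\gamma$ differ by $O(s)$ at time $t$ and remain ordered. Taking means over the heights from $t_0-t$ to $s'/2$, we obtain
\[
\avg_{\tilde\gamma}w\le\avg_\gamma w+CA^2 .
\]
By Proposition~\ref{MP}, $k_{G_0}(x,t)$ exceeds the left side by at most a negligible quantity. Together with \eqref{kw}, this gives
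\begin{equation}\label{inside}
w\le\max_{M\le2^iM\le s'}W(2^iM)+CA^2\qquad\text{essentially on }\cC(s).
\end{equation}

For $j\ge0$, let $\alpha_j$ be the least $A\ge\lambda_1$ such that $|U'|\le A$ essentially on $\cC(2^jMA^{-4})$. The sequence $\alpha_j$ is nondecreasing and is $O(\delta_0)$. Apply the second conclusion of Lemma~\ref{straight} with $G=M$ and $\ve$ comparable to $\alpha_0^{8/7}$, and then apply \eqref{drop} at the intermediate scales. This gives
\[
W(M)\le\bar w+C\alpha_0^{8/7}\log(1/\alpha_0).
\]
Next sum \eqref{drop}, using $A=\alpha_i$ at scale $2^iM$ for $i\le j$, and $A=\alpha_j$ at the next $2\log_2(1/\alpha_j)+O(1)$ scales. By \eqref{inside} and reflection, for small $\delta_0$,
\begin{equation}\label{onesided}
\max\{w-\bar w,\ \bar z-z\}\le\sum_{i\le j}\alpha_i^{9/8}\qquad\text{essentially on }\cC(2^jM).
\end{equation}
The exceptional parts in \eqref{min} and \eqref{onesided} are bounded by $CV_{2G_0}^{1/2}$, so these inequalities can be added. We get
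\begin{equation}\label{twosided}
|U'|\le C\lambda_1+C\sum_{i\le j}\alpha_i^{9/8}\qquad\text{essentially on }\cC(2^jM).
\end{equation}

Step 4: Iteration. Put $A_0=\lambda_1^{0.95}$ and $A_{i+1}=A_i^{0.95}$. Let $j_i$ be the first index with $\alpha_{j_i}>A_i$. Suppose that $j_0\le\log_2\Lambda$. We claim that
\[
j_{i+1}\le j_i+5\log_2(1/A_i)\qquad\text{for every }i.
\]
At the first $i$ for which this fails, use \eqref{twosided} with $j=j_i+\lceil4\log_2(1/A_i)\rceil$. Its right side is at most
\[
C\lambda_1+C\sum_{l\le i}A_{l+1}^{9/8}\log(1/A_l)\le A_i,
\]
because $0.95\cdot\frac98>1$ and $A_i\lesssim\delta_0$. Then $\alpha_{j_i}\le A_i$, a contradiction. The indices used here are $O(\log\Lambda)$, which fixes $N_1$. The claim is itself impossible, since $A_i\to1$ while $\alpha_j\lesssim\delta_0$. Thus $\alpha_j\le A_0$ for all $j\le\log_2\Lambda$.

By \eqref{onesided}, $w-\bar w$ and $\bar z-z$ are essentially at most $\lambda^{1.05}$ on $\cC(\Lambda M/2)$. The function $w$ is convex in $U$, and $z$ is concave. Average over points $(x,t)$ in this cone at distance at least $c_0\Lambda M$ from its sides, and use Jensen's inequality. We find a point with
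\[
\cF(x,t,2M)\le\bar w-\bar z+3\lambda^{1.05}.
\]
The triple $(x,t,2M)$ is a competitor in Step 1, and its penalty is lower by at least $c_0\lambda$. For large $L_0$ this contradicts minimality.
\end{proof}

\subsection{The amplitude at large scales}\label{s52}

\begin{proposition}\label{large}
Let $\tau$ be sufficiently large, $\eta\le1/\tau$ and $200\tau\le t\le T$. On every regular characteristic $\gamma$ over $[t-\tau,t]$,
\[
\avg_\gamma|U-U_*|\lesssim(\log\tau)^{-200}.
\]
\end{proposition}

\begin{proof}
Write $G(s)=s\exp(-(\log s)^{1/4})$. Follow the backward $2$-characteristic from a regular point at a time $t'\ge100\tau$. Starting at $t'$, divide it into consecutive time intervals $I_j$ of length $2^j\tau$. Stop when the length lies in $[t'/16,t'/8]$. Proposition~\ref{MP}, with $G=G(2^j\tau)$, gives
\[
\avg_{I_j}w\le\avg_{I_{j+1}}w+C\exp\big(-c_0(\log(2^j\tau))^{1/4}\big).
\]
The sum of these errors is $O((\log\tau)^{-200})$. On the last interval $I$, use Proposition~\ref{MP} with $G=|I|G(\tau)/\tau$. There $|k_G-2|\lesssim\eta(\tau/G(\tau))^{1/2}$ by \eqref{basic}. One more application on $I_0$ shows that, at the chosen regular point,
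\[
k_{G(\tau)}\le2+C(\log\tau)^{-200}.
\]

Combine this with \eqref{kw}, the reflected bound for $z$, and Lemma~\ref{lower} with $L=\tau^{1/2}$. By Proposition~\ref{decay}, the function $(|U-U_*|-C(\log\tau)^{-200})_+$ has mean at most $C\exp(-c_0(\log\tau)^{1/8})$ on squares of side $\tau$ in $t\ge100\tau$. Now apply \eqref{transfer} with $G=\tau\exp(-(\log\tau)^{1/9})$.
\end{proof}

\subsection{Proof of Proposition~\ref{Boot}}
We return to \eqref{boot} with $\delta\ll\delta_0$. Set
\[
\ve_1=\delta^{1+1/72},\qquad\ve_2=\delta^{1+1/144},\qquad\tau_*=\exp(\delta^{-1/144}),\qquad T_0=\tau_*^2 .
\]
Choose $\eta\le1/\tau_*$ so small that \eqref{basic} and the Sobolev inequality give the improved bounds for $t\le10T_0$. It remains to prove them at $t=T$ when $T\ge10T_0$. All lengths used below are $O(\tau_*/\delta)\ll T_0$, and all times exceed $T_0$.

Step 1: Dissipation in thin strips. Apply Proposition~\ref{HL} to a line of slope one, with
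\[
\bar U=U_*,\qquad A=C\delta,\qquad\tau=R\ge\delta^{-3/2},\qquad\ve=\delta^{1/6},\qquad\theta=1,
\]
and average over $r_0\in[-1,0]$. By \eqref{basic} and \eqref{DS}, $D(\Pi)\lesssim\delta^2R$. H\"older's inequality then gives $[\nn]\lesssim\delta^2R(\ve\delta R)^{-2/3}\le\delta^{2+2/9}R$. By \eqref{sumN} with $G=\delta^{1/3}R$, we have $A\sum\cN_i\lesssim\delta^{7/3}R$. The right side of \eqref{HLest} is therefore $O(\delta^{13/6}R)$.

Sum this bound over $\delta^{-1/6}$ consecutive windows, using \eqref{basic} for the boundedly many windows next to $t=T$. We conclude that, for $R'\ge\delta^{-5/3}$,
\begin{equation}\label{thin}
\mu(S)\lesssim\delta^{13/6}R'\quad\text{for each strip $S$ of slope $\pm1$, duration $O(R')$ and width $O(\delta^{1/3}R')$.}
\end{equation}

Step 2: The flux on short windows. Let $\Gamma$ be a regular $2$-characteristic or a horizontal translate of one. Let $\tau\gtrsim\delta^{-23/24}$. Apply Proposition~\ref{HL} with
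\[
\bar U=U_*,\qquad A=C\delta,\qquad d=\tau/10,\qquad\ve=\delta^{1/12},\qquad\theta=C_1\delta .
\]
Now $R$ is comparable to $\tau/\delta$, and $\Pi$ lies within $O(\delta R)$ of a line of slope $-1$. Use \eqref{thin}, and then \eqref{DS} and \eqref{trace} with $G=\delta^{1/3}R$. This gives $D(\Pi)+\sum\cN_i\lesssim\delta^{13/6}R$, and hence
\[
[\nn]\lesssim\tau(\delta^{25/12}/\tau)^{2/3}\lesssim\ve_1^2\tau .
\]
The trace of $\cE$ is $O(\delta^3\tau)$ on a regular characteristic. The same holds for translates after averaging over a unit interval of translations. In both cases the right side of \eqref{HLest} is $O(\ve_1^2\tau)$.

Now let $\gamma$ be regular on $[t-\tau,t]$, where $1/\delta\le\tau\le2\tau_*$. Cover this interval by windows of length comparable to their distance from $t$. Leave out the last $\delta^{1/24}\tau$ units of time, where we use \eqref{boot} and \eqref{flux1}. We obtain a function $\zeta=-2+O(\delta)$, with $\TV\zeta\lesssim\delta\log(1/\delta)$, such that
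\begin{equation}\label{smallflux}
\int_\gamma\big((z-\zeta)^2+\sigma^2\big)+\sup_r\int_{\gamma+r}K*\sigma^2\lesssim\ve_1^2\tau .
\end{equation}

Step 3: The amplitude. By \eqref{ricineq}, \eqref{ode} and \eqref{smallflux} with $\tau=1/\ve_1$, we have $\rho,\sigma\le C\ve_1$ for $t\ge2T_0$.

Let $t\ge3T_0$, and draw $\gamma$ backward from a maximum or minimum point of $w(\cdot,t)$. There $\rho=0$, so \eqref{ricineq} and \eqref{smallflux} give
\[
\int_\gamma\cG m\lesssim\ve_1^2\tau\qquad\text{on }[t-\tau,t],\quad 1/\ve_1\le\tau\le2\tau_* .
\]
By \eqref{wz}, the extreme value differs from $W(1/\ve_1)$ by $O(\ve_1)$. Since $P_-\lesssim K*\sigma^2$, Lemma~\ref{straight} applies with $\ve=\ve_1$ at each dyadic scale in this range. At the last scale we use Proposition~\ref{large}. Together with the reflected argument, this yields
\begin{equation}\label{amp}
\|U(t)-U_*\|_{L^\infty}\lesssim\ve_1\log\tau_*+(\log\tau_*)^{-200}\lesssim\ve_2 .
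\end{equation}
Combining \eqref{amp} with the upper bounds on $\rho$ and $\sigma$, we also get $\int_x^{x+1}(|\rho|+|\sigma|)\lesssim\ve_2$.

Step 4: The local energy. Given a unit interval at time $T$, draw a regular $2$-characteristic $\gamma$ backward from it. Let $\tau=\delta^{-1-1/288}$. By \eqref{own} and \eqref{smallflux}, there is $t_1\in[T-\tau,T]$ with
\[
\cG m(\gamma(t_1),t_1)\lesssim\delta/\tau+\ve_1^2 .
\]
By \eqref{micro}, \eqref{pseudo} and \eqref{amp}, the density
\[
m+(\rho^2-\sigma^2)/c=2\rho^2+O(\ve_2m)
\]
has flux $O(\ve_2m)$ relative to $\gamma$. Its production is
\[
2(F-P/h^2)\big(2\rho+(c^{-1}-1)(\rho-\sigma)\big)\le C\ve_2\mu+C\delta^2(|\rho|+|\sigma|).
\]
Test with a fixed cutoff in $x-\gamma(t)$ that equals one on $[-1,1]$, and use \eqref{basic}. We find
\[
\int_{|x-\gamma(T)|\le1}\rho^2(\cdot,T)\lesssim\delta/\tau+\ve_1^2+\ve_2\delta^2\tau\lesssim\delta^{2+1/288}.
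\]
The same bound holds for $\sigma$. For small $\delta$, these bounds and \eqref{amp} give \eqref{boot} with $\delta/2$. \qed

\appendix
\section{Removal of the truncation}\label{app}

\begin{lemma}\label{strong}
Let $U_n$ be global solutions of the truncated systems that satisfy \eqref{boot} and converge locally uniformly, with data converging in $H^1_{\rm loc}$. Then $F_n\to0$ in $L^1_{\rm loc}$, and $\rho_n,\sigma_n$ converge in $L^2_{\rm loc}(\R\times[0,\infty))$.
\end{lemma}

\begin{proof}
The first claim follows from $F_n\le2\mu_n/n$ and \eqref{basic}. For the second we adapt the argument of \cite{ZZ}. We work locally in $t>0$, where $\rho_n$ and $\sigma_n$ are uniformly bounded above.

By \eqref{renorm} with $\lambda=0$, the sequence $|\rho_n|(\sigma_n^2+F_n)$ is bounded in $L^1_{\rm loc}$. With constant $\lambda$, the same identity then bounds $\lambda|\rho_n|(|\rho_n|-\lambda)_+$ in $L^1_{\rm loc}$. Thus $\rho_n^2$ and $\sigma_n^2$ are equi-integrable. Pass to a subsequence that generates a Young measure, and denote weak limits by bars.

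Bounded truncations of $\rho_n$ and $\sigma_n$ satisfy balance laws with the distinct speeds $\pm c$ and with sources bounded in $L^1_{\rm loc}$. By Murat's lemma and the div-curl lemma \cite{Da}, the Young measure of $(\rho_n,\sigma_n)$ is a product. In particular $\overline{|\rho|}\;\overline{\sigma^2}\in L^1_{\rm loc}$. The functions $P_n$ are uniformly Lipschitz in $x$, and the time derivatives of the truncations are bounded in $L^1_tW^{-1,1}_{x,\rm loc}$. Their products therefore converge to the products of the weak limits \cite[Lemma~5.1]{Li}.

Let $\phi(r)=r^2-(r+\lambda)_-^2$, with $\lambda>0$ constant. Then $\phi'(r)=2\max(r,-\lambda)$, and
\[
g(r):=2r\phi-r^2\phi'=-2\lambda(r+\lambda)_-^2-2\lambda^2(r+\lambda)_- .
\]
Passing to the limit in \eqref{L} gives
\[
h^{3/4}\cL\overline{\phi}=\nu\overline g+\bar f\,\overline{\phi'},\qquad h^{3/4}\cL\bar\rho=\nu\overline{\rho^2}+\bar f .
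\]
Since $c_x$ and $\bar\rho$ belong to $L^\infty_tL^2_{\rm loc}$, the commutator lemma of \cite{DL} justifies the chain rule for these transport equations. Put
\[
\Delta=\overline{\rho^2}-\bar\rho^2,\qquad\Delta_\lambda=\overline\phi-\phi(\bar\rho),\qquad j=\overline{(\rho+\lambda)_-}-(\bar\rho+\lambda)_- .
\]
By convexity, $0\le\Delta_\lambda\le\Delta$ and $0\le j\le\overline{|\rho|}$. Subtracting the equation for $\phi(\bar\rho)$ gives
\begin{align*}
h^{3/4}\cL\Delta_\lambda&=-2\nu\lambda(\Delta-\Delta_\lambda)-\nu\phi'(\bar\rho)\Delta+2(\bar f-\nu\lambda^2)j\\
&\le-2\nu\bar\rho\Delta_\lambda+2(\bar f-\nu\lambda^2)_+\,j .
\end{align*}
As $\Delta_\lambda\in L^\infty_tL^2_{\rm loc}$, we may use the chain rule again to get
\[
h^{3/4}\cL\sqrt{\Delta_\lambda+\ve}\le2\nu|\bar\rho|\sqrt\ve+\ve^{-1/2}(\bar f-\nu\lambda^2)_+\overline{|\rho|}.
\]
Let $\lambda\to\infty$, using dominated convergence, and then let $\ve\to0$. We obtain $\cL\sqrt\Delta\le0$.

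For a spatial cutoff $\chi\ge0$, identity \eqref{micro} gives $\int\chi\,\overline m(\cdot,t)\le\int\chi\,m(\cdot,0)+C_\chi t$. The limits $\bar\rho$ and $\bar\sigma$ are weakly continuous at $t=0$. Hence $\Delta(\cdot,t)\to0$ in $L^1_{\rm loc}$ as $t\to0$ outside a null set. Integrating $\cL\sqrt\Delta\le0$ over trapezoids gives $\Delta=0$. The argument for $\sigma_n$ is the same.
\end{proof}

\end{document}
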